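\documentclass[12pt]{amsart}

\usepackage{enumerate,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\Mp}{\mathscr{M}^p(\overline{\X},\overline{\Y})}
\newcommand{\En}{\mathsf{E}^p_q}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dtext}{\textnormal d}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\def\le{\leqslant}
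\def\ge{\geqslant}

\begin{document}

\title[Neohookean minimizers are homeomorphisms]{Neohookean minimizers between smooth plates are homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Iwaniec, Onninen, Pankka and Radice conjectured that a monotone Sobolev deformation of planar domains which minimizes the frictionless energy $\int |Dh|^p+(\det Dh)^{-q}$ is a homeomorphism. They proved this when $2/p+1/q\le 1$, where finite energy alone forces injectivity. We prove the conjecture for all $p\ge 2$, all $q>0$ and all domains of class $\CC^{2,\alpha}$, with no convexity, symmetry or smallness assumption. Every minimizer is a homeomorphism of the closed domains, its gradient and the reciprocal of its Jacobian are integrable to every power, and it solves the Euler--Lagrange system. The proof rests on a parabolic flow of diffeomorphisms which dissipates both terms of the energy at once.
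\end{abstract}

\maketitle

\section{Introduction}

Let $\X,\Y\subset\R^2\simeq\mathbb C$ be plates, that is, bounded domains, of the same topological type. We look for a deformation of $\X$ onto $\Y$ with the least neohookean energy
\begin{equation}\label{energy}
\En[h]=\int_\X\left[\,|Dh|^p+\frac1{(\det Dh)^q}\right]\dtext x,\qquad p\ge2,\quad q>0 .
\end{equation}
This functional goes back to J.~M.~Ball~\cite{Ba81}. No boundary values are prescribed, so the edge of the plate slides along $\partial\Y$ without friction.

The direct method leads to the class $\Mp$ of orientation preserving \emph{monotone} mappings in $\W^{1,p}(\X,\R^2)$. These are continuous surjections $\overline\X\to\overline\Y$ under which every point has a connected preimage. For Lipschitz domains, Iwaniec, Onninen, Pankka and Radice~\cite{IOPR} established three facts.
\begin{itemize}
\item The energy attains its minimum in $\Mp$.
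\item If $\frac2p+\frac1q\le1$, every map of finite energy in this class is a homeomorphism of $\X$ onto $\Y$. The reason is that its distortion is integrable, see~\cite{IS}.
\item For all other exponents, a map of finite energy can squeeze segments into points.
\end{itemize}
They predicted that a minimizer never does so.

\begin{conjecture}[{\cite[Conjecture 1.3]{IOPR}}]\label{conj}
For $p\ge2$ and $q>0$, all minimizers of $\En$ in $\Mp$ are homeomorphisms.
\end{conjecture}

In the range $\frac2p+\frac1q>1$, which contains the whole quadratic case $p=2$, this was known for circular annuli~\cite{IOne} and for $\X=\Y$~\cite{IOPR}. In closely related problems squeezing does save energy. Minimizers of the Dirichlet integral lose injectivity already between annuli~\cite{IOan}. For the energy~\eqref{energy} with mixed boundary conditions, non-injective maps can do better than all Lipschitz competitors~\cite{AKM}.

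We prove the conjecture for all exponents when the boundaries are of class $\CC^{2,\alpha}$, $0<\alpha<1$. Call $h_\circ\in\Mp$ a \emph{local minimizer} if $\En[h_\circ]<\infty$ and $\En[h_\circ]\le\En[h]$ for all $h\in\Mp$ that are sufficiently close to $h_\circ$ in the norm of $\W^{1,p}$.

\begin{theorem}\label{thm:homeo}
Let $\X$ and $\Y$ be bounded planar domains of class $\CC^{2,\alpha}$, and let $p\ge2$, $q>0$. Every local minimizer $h_\circ\in\Mp$ of $\En$ is a homeomorphism of $\overline\X$ onto $\overline\Y$. Moreover, $h_\circ\in\W^{1,m}(\X,\R^2)$ and $h_\circ^{-1}\in\W^{1,m}(\Y,\R^2)$ for every $m<\infty$.
\end{theorem}

In particular, the energy attains its infimum among homeomorphisms. The theorem applies to any number of holes and to any shape of the target.

The main obstacle is that the variation $h_\circ+\varepsilon\varphi$ may have infinite energy for every $\varepsilon\neq0$. For this reason it is a long-standing problem of Nonlinear Elasticity whether minimizers satisfy the Euler--Lagrange system~\cite{Ba02}. Even the integrability of the Piola--Kirchhoff stress
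\begin{equation}\label{stress}
S=p\,|Dh|^{p-2}Dh-q\,(\det Dh)^{-q-1}\cof Dh
\end{equation}
does not follow from finite energy. Theorem~\ref{thm:homeo} is a consequence of the next result, which settles these questions for the present model.

\begin{theorem}\label{thm:reg}
Under the assumptions of Theorem~\ref{thm:homeo} there is $c>0$ such that
\begin{equation}\label{exp}
\int_\X\exp\Big(c\sqrt{|Dh_\circ|^p+(\det Dh_\circ)^{-q}}\,\Big)\,\dtext x<\infty .
\end{equation}
For every $1\le r<2$ we have $h_\circ\in\W^{2,r}(\X)$ and $S\in\W^{1,r}(\X)$. The Euler--Lagrange system $\Div S=0$ holds in $\X$, and the traction $Sn$ is normal to $\partial\Y$ almost everywhere on $\partial\X$.
\end{theorem}

For comparison, the regularity theory of Bauman, Owen and Phillips~\cite{BOP} concerns $p=2$ and starts from a solution with H\"older continuous gradient. Guerra and Tione~\cite{GT} have shown that polyconvexity alone does not prevent singular minimizers in the plane.

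\begin{remark}
Our argument is global and uses the curvature of both boundaries. It does not settle Conjecture~\ref{conj} for domains that are merely Lipschitz. Nor do we prove that $Dh_\circ$ and $1/\det Dh_\circ$ are bounded.
\end{remark}

Our competitors are produced by the parabolic system
\begin{equation}\label{model}
\partial_th=\cL h:=\sum_{i,j}\ba^{ij}\,\partial_i\partial_jh,\qquad \ba=\Big(I+\frac{Dh^{T}Dh}{\det Dh}\Big)^{-1}.
\end{equation}
When $\det Dh\equiv1$ this is the mean curvature flow of a Lagrangian graph, studied by Wang~\cite{Wa} and Smoczyk~\cite{Sm}. A different flow of diffeomorphisms was found by Andrews and Carapetis~\cite{AC}. The key point, proved in Section~\ref{sec:id}, is that~\eqref{model} dissipates, up to boundary terms, the integral of every power $|Dh|^m$, $m\ge 2$, and of every convex function of the Jacobian. We start the flow from diffeomorphisms close to $h_\circ$. The energy cannot drop appreciably below its minimum, so the dissipation is bounded, and this gives a degenerate estimate of the second derivatives of $h_\circ$. Testing a minimizer with an auxiliary flow in this way follows the flow interchange idea of Matthes, McCann and Savar\'e~\cite{MMS}. We then obtain~\eqref{exp} by applying the Sobolev inequality to one scalar stress in $\X$ and to another in $\Y$.

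\section{Preliminaries}

\subsection{Notation}
We write $F=Dh$, $J=\det F$ and $s=\frac12|F|^2$, where $|F|$ is the Hilbert--Schmidt norm. The cofactor matrix satisfies $(\cof F)^TF=JI$, and $GL^+$ is the set of matrices with $J>0$. The divergence of a matrix is taken row by row. The outer unit normals of $\X$ and $\Y$ are $n$ and $\nu$. The curvatures of the boundaries are $\kappa_\X$ and $\kappa_\Y$, positive for a disk. We write $\int$ for the integral over $\X$ and $\oint$ for the arclength integral over $\partial\X$.

\subsection{Doubling the plates}
Map $\X$ conformally onto a domain bounded by circles. By the Kellogg--Warschawski theorem~\cite{Po} this is a $\CC^{2,\alpha}$-diffeomorphism of the closures. Two copies of the circle domain, glued along the boundary, form a closed Riemann surface $\widehat\X$ with an anticonformal involution. Fix a smooth conformal metric on $\widehat\X$ which is invariant under the involution, and write it on $\X$ as $e^{2\phi}|\dtext x|^2$. The curvature of this metric is bounded, and $\partial\X$ is geodesic. Hence
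\begin{equation}\label{phi}
\phi\in\CC^1(\overline\X)\cap\CC^\infty(\X),\qquad\Delta\phi\in\LL^\infty(\X),\qquad\partial_n\phi=-\kappa_\X .
\end{equation}
In the same way we obtain $\widehat\Y$ and a function $\psi$ on $\overline\Y$ with $\partial_\nu\psi=-\kappa_\Y$.

\begin{definition}
An orientation preserving diffeomorphism $h\colon\overline\X\to\overline\Y$ is \emph{reflectable} if its extension by reflection is a $\CC^{2,\alpha}$-diffeomorphism $\widehat\X\to\widehat\Y$.
\end{definition}

Such a map preserves the normal and the tangential directions on the boundary:
\begin{equation}\label{bc}
Fn=\lambda_\perp\nu,\qquad F(in)=\lambda_\parallel\, i\nu,\qquad \lambda_\perp,\lambda_\parallel>0 .
\end{equation}
The trace inequalities in $\X$ and in $\Y$ give, for Lipschitz functions $g\ge0$ on $\overline\X$,
\begin{equation}\label{trace}
\oint g\le C\int\big(|\nabla g|+g\big),\qquad \oint g\,\lambda_\parallel\le C\int\big(|F||\nabla g|+Jg\big).
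\end{equation}

\subsection{Approximation up to the boundary}
We use two known results. First, every $h\in\Mp$ is a limit, uniformly and in $\W^{1,p}$, of smooth diffeomorphisms of the open domains~\cite{IOmono,IKO}. Second, an injective piecewise linear map $\gamma$ on the boundary of a square $\mathbf Q$ of side $\delta$ extends to a finitely piecewise affine homeomorphism $g$ with $\int_{\mathbf Q}|Dg|^p\le C_p\,\delta\int_{\partial\mathbf Q}|\gamma'|^p$, see~\cite{Ra}.

\begin{lemma}\label{lem:approx}
Every $h\in\Mp$ is a strong $\W^{1,p}$-limit of reflectable diffeomorphisms.
\end{lemma}

\begin{proof}
We may assume that both domains are bounded by circles. Near each circle use logarithmic coordinates $(\sigma,\tau)$, with $\sigma\in\R/2\pi\mathbb Z$ and $\tau>0$ inside the domain.

On a boundary circle $h$ is given by a nondecreasing function $\varphi(\sigma)$ of class $\W^{1-1/p,p}$. Let $u(\sigma,\tau)-\sigma$ be the Poisson integral of $\varphi(\sigma)-\sigma$. Then $u_\sigma>0$, $u\in\W^{1,p}$ near $\tau=0$, and $\|u_\sigma(\cdot,\tau)\|_p$ is nonincreasing in $\tau$. Attach the collars $-2\delta\le\tau\le0$ to both domains and extend $h$ by
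\[
h(\sigma,\tau)=\big(u(\sigma,\min\{|\tau|,\delta\}),\,\tau\big).
\]
The extension is monotone, and its $p$-energy in the collars tends to zero with $\delta$. Return to $\X$ and $\Y$ by diffeomorphisms which are $\CC^1$-close to the identity and are translations in $\tau$ near the boundary. This reduces the lemma to the case where $h(\sigma,\tau)=(\varphi(\sigma),\tau)$ in a collar of each circle, with $\varphi$ a smooth diffeomorphism. It suffices to approximate such $h$ by smooth diffeomorphisms that equal $h$ near $\partial\X$. We change the coordinate $\sigma$ in the target so that $h$ is the identity in the collar.

Let $g_j\to h$ be smooth diffeomorphisms of the open domains. Passing to a subsequence, fix a level $\tau_1$ in the collar such that $\gamma_j=g_j(\cdot,\tau_1)$ tends to $(\sigma,\tau_1)$ in $\W^{1,p}$. After an arbitrarily small $\W^{1,\infty}$-perturbation, $g_j$ is piecewise affine near this level. Fix a small $\delta$ with $2\pi/\delta\in\mathbb N$. The set where the uncentered maximal function of $|\gamma_j'-(1,0)|$ exceeds $\frac12$ has measure tending to zero. For large $j$ it therefore misses some translate $\{\sigma_k\}$ of $\delta\mathbb Z$, and then
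\[
|\gamma_j(\sigma)-\gamma_j(\sigma_k)-(\sigma-\sigma_k,0)|\le\tfrac12|\sigma-\sigma_k|\qquad\text{for all }\sigma .
\]
Thus the nearly vertical segments from $(\sigma_k,\tau_1-\delta)$ to $\gamma_j(\sigma_k)$ are disjoint and meet the curve $\gamma_j$ only at their endpoints. Divide the strip $\tau_1-\delta\le\tau\le\tau_1$ into squares by the lines $\sigma=\sigma_k$. Redefine $g_j$ to be the identity below the strip, to map the vertical sides linearly onto the segments, and to be the extension from~\cite{Ra} in each square. For large $j$, the $p$-energy of the new homeomorphism in the strip is at most $C\delta$.

It remains to round off finitely many edges and vertices by the usual local procedure, see~\cite{MP}. Mollification keeps the Jacobian positive along an edge, since the two gradients differ by a matrix of rank at most one. At a vertex one inserts a rescaled copy of a fixed diffeomorphism of a disk. The derivatives stay bounded and converge almost everywhere. Finally let $j\to\infty$ and then $\delta\to0$.
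\end{proof}

\subsection{Jacobians and change of variables}\label{sec:jac}
Suppose that $h_j\rightharpoonup h$ in $\W^{1,p}$ and $J_{h_j}\ge0$. Then $J_{h_j}\rightharpoonup J_h$ in $\LL^1_{\rm loc}$, see~\cite[Lemma 2.6]{IOPR}. By convexity and monotone convergence,
\begin{equation}\label{lsc}
\int J_h^{-q}\le\liminf_{j\to\infty}\int(J_{h_j}+\delta_j)^{-q}\qquad\text{whenever }\delta_j\searrow0 .
\end{equation}
If $h\in\Mp$ has finite energy, there is a measurable $f\colon\Y\to\X$ with $f(h(x))=x$ almost everywhere, and $\int_\Y g\circ f=\int_\X gJ$ for measurable $g\ge0$. See~\cite[Theorem 1.8 and Lemma 2.5]{IOPR}.

\subsection{Weights of linear growth}
Let $w\ge0$ satisfy $\int_{B\cap\X}w\le K\rho$ for every disk $B$ of radius $\rho$. The Meyers--Ziemer inequality~\cite{MZ}, combined with an extension operator, states that
\begin{equation}\label{MZ}
\int|b|\,w\le C(\X)\,K\,\|b\|_{\W^{1,1}(\X)} .
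\end{equation}

\section{Dissipation identities}\label{sec:id}

In this section $h$ is smooth and $J>0$. Let $\lambda_1,\lambda_2$ be the singular values of $F$. In the principal axes, the matrix $\ba$ from~\eqref{model} equals $\operatorname{diag}(\lambda_2,\lambda_1)/(\lambda_1+\lambda_2)$. Hence
\begin{equation}\label{aprop}
\tr\ba=1,\qquad\tr(F\ba F^T)=J,\qquad|F\ba|\le\sqrt J .
\end{equation}
Put $|\xi|_\ba^2=\langle\ba\xi,\xi\rangle$. We measure the second derivatives of $h$ by
\[
\cH^2=\sum_{k,l}|\nabla F_{kl}|_\ba^2 .
\]
Since $h_z\ne0$, the rotation angle $\vartheta=\arg h_z$ is locally defined. We introduce three vector fields:
\[
U=\tfrac12\big(F^T\Delta h-\nabla s\big),\qquad V=(\partial_2\vartheta,-\partial_1\vartheta),\qquad T=U+JV .
\]
Their divergences contain no third derivatives. Indeed, $\Div V=0$ and $\Div U=\frac12(|\Delta h|^2-|D^2h|^2)$.

\begin{lemma}\label{lem:id}
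We have
\begin{align}
(\cof F)^T\cL h&=\ba\nabla J-JV,\label{id1}\\
F^T\cL h&=\ba\nabla s+U+T,\label{id2}\\
\langle\cL h,\Delta h\rangle&=\cH^2+\Div U,\label{id3}\\
\Div T-\langle T,\nabla\log s\rangle&\le\tfrac12\cH^2 .\label{id4}
\end{align}
\end{lemma}

\begin{proof}
The statements are invariant under rotations of both planes and under multiplication of $h$ by a positive constant. So assume that, at the given point, $F=\operatorname{diag}(\lambda_1,\lambda_2)$ with $\lambda_1+\lambda_2=1$. We do not order $\lambda_1$ and $\lambda_2$. The six second derivatives form two triples,
\[
(u,v,w)=(h^1_{11},h^2_{12},h^1_{22})\qquad\text{and}\qquad(h^2_{22},h^1_{12},h^2_{11}),
\]
which are exchanged when the indices $1$ and $2$ are exchanged in both planes. The first components of our vectors involve only the first triple:
\begin{align*}
(\cL h)^1&=\lambda_2u+\lambda_1w,& \partial_1s&=\lambda_1u+\lambda_2v,\\
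\partial_1J&=\lambda_2u+\lambda_1v,& U^1&=\tfrac12(\lambda_1w-\lambda_2v),\\
V^1&=v-w,& T^1&=\tfrac12(\lambda_1-\lambda_2)(\lambda_1w+\lambda_2v).
\end{align*}
Substitution gives the first components of~\eqref{id1} and~\eqref{id2}. The second components follow by symmetry.

Each scalar in~\eqref{id3} and~\eqref{id4} is the sum of a quadratic form in the first triple and the symmetric form in the second. For $\cH^2$, $\Div U$ and $\Div T=\Div U+\langle\nabla J,V\rangle$ the first forms are, respectively,
\[
\lambda_2u^2+v^2+\lambda_1w^2,\qquad uw-v^2,\qquad(u-v)(\lambda_1w+\lambda_2v).
\]
The first two add up to $(\lambda_2u+\lambda_1w)(u+w)$, which proves~\eqref{id3}. The first triple contributes to the left side of~\eqref{id4} the amount
\begin{align*}
\frac{(\lambda_1w+\lambda_2v)(\lambda_2u-\lambda_1v)}{\lambda_1^2+\lambda_2^2}
&\le\frac{\big(\lambda_2u+(\lambda_2-\lambda_1)v+\lambda_1w\big)^2}{4(\lambda_1^2+\lambda_2^2)}\\
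&\le\tfrac12\big(\lambda_2u^2+v^2+\lambda_1w^2\big).
\end{align*}
The last step is the Cauchy--Schwarz inequality, together with the relation $\lambda_2+(\lambda_2-\lambda_1)^2+\lambda_1=2(\lambda_1^2+\lambda_2^2)$.
\end{proof}

For $m\ge2$ we write
\[
\mu=|F|^{m-2},\qquad\Delta_mh=\Div(\mu F),\qquad A_m=\mu\cof(F^TF).
\]
The matrix $A_m$ is positive definite and has trace $|F|^m$. Since $\mu F^TF=|F|^mI-A_m$, we have
\begin{equation}\label{noether}
F^T\Delta_mh=\tfrac{m-1}m\nabla|F|^m-\Div A_m .
\end{equation}

\begin{lemma}\label{lem:diss}
Let $m\ge 2$ and $\epsilon=1-\frac2m$. Then
\[
\langle\cL h,\Delta_mh\rangle\ge\tfrac12\mu\cH^2+\Div\big(\mu(U+\epsilon T)\big).
\]
\end{lemma}

\begin{proof}
By~\eqref{id2} and~\eqref{id3},
\begin{multline*}
\langle\cL h,\Delta_mh\rangle-\Div\big(\mu(U+\epsilon T)\big)\\
=\mu\cH^2+\langle\nabla\mu,\ba\nabla s\rangle+(1-\epsilon)\langle\nabla\mu,T\rangle-\epsilon\mu\Div T .
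\end{multline*}
The second term on the right is nonnegative, and $(1-\epsilon)\nabla\mu=\epsilon\mu\nabla\log s$. Now apply~\eqref{id4}.
\end{proof}

The quantity $\cH$ degenerates where the distortion is large, but it controls several combinations of second derivatives without loss.

\begin{lemma}\label{lem:point}
With an absolute constant $C$,
\begin{gather}
|DF|\le C\,|F|J^{-1/2}\,\cH,\qquad|(\cof F)\xi|\le C\,|F|\,|\xi|_\ba,\label{pt1}\\
|\nabla J|\le C\,|F|\,\cH,\qquad\big|\nabla(J/|F|)\big|\le C\,\cH,\label{pt2}\\
|\Div A_m|+|\nabla(\mu J)|+\sqrt J\,|\Delta_mh|\le Cm\,|F|^{m-1}\cH .\label{pt3}
\end{gather}
\end{lemma}

\begin{proof}
Take principal axes with $\lambda_1\ge\lambda_2$. Then $\ba^{22}\ge\frac12$ and $\ba^{11}\ge\lambda_2/(2\lambda_1)$, which gives~\eqref{pt1}. All second derivatives except $h_{11}$ are bounded by $C\cH$, and $h_{11}$ enters $\nabla J$ with the factor $\lambda_2$. This gives the bound for $\nabla J$. Since $\cof F$ is divergence free,
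\[
(\Div A_m)_i=\sum_{k,j}(\cof F)_{kj}\,\partial_j\big(\mu\,(\cof F)_{ki}\big),
\]
so the second inequality in~\eqref{pt1} bounds $\Div A_m$. The other estimates follow from the product rule and $\sqrt J\le|F|$.
\end{proof}

\section{The flow}

\subsection{Local existence}
We adapt~\eqref{model} to the boundary by adding terms of lower order:
\begin{equation}\label{flow}
\partial_th=\cL h+F\nabla\phi-J\,\nabla\psi(h)+2F\ba\,\nabla(\psi\circ h-\phi).
\end{equation}
These terms come from the Christoffel symbols of the metrics $e^{2\phi}|\dtext x|^2$ and $e^{2\psi}|\dtext y|^2$. By~\eqref{aprop}, the right side equals $\sum\ba^{ij}\,\nabla\dtext h(\partial_i,\partial_j)$, where $\nabla\dtext h$ is the covariant Hessian. The endomorphism $\ba$ is conformally invariant. Thus~\eqref{flow} is the restriction to $\X$ of the system $\partial_th=e^{2\phi}\tr(\ba\,\nabla\dtext h)$ for maps $\widehat\X\to\widehat\Y$, with the factor $e^{2\phi}$ extended evenly. In conformal charts this system reads
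\begin{equation}\label{chart}
\partial_th=\varrho(x)\,\cL h+B(x,h,Dh),
\end{equation}
where $\varrho>0$ and $B$ are locally Lipschitz.

The system is parabolic with scalar principal part, and the surfaces are closed. By Schauder estimates~\cite{Li} and the contraction principle, every $\CC^{2,\alpha}$-diffeomorphism is the initial value of a unique solution of class $\CC^{2+\alpha,1+\alpha/2}$. The time of existence depends only on the $\CC^{2,\alpha}$-norm and a lower bound for the Jacobian. We continue the solution as long as it keeps this regularity and $J>0$. It then consists of local diffeomorphisms of degree one, hence of diffeomorphisms.

If the initial map is reflectable, uniqueness shows that every $h(t)$ is reflectable. From now on a \emph{solution} of~\eqref{flow} means a solution of this kind. It is smooth in $\X$ for $t>0$, it satisfies~\eqref{bc}, and on $\partial\X$ the velocity $\partial_th$ is tangent to $\partial\Y$.

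\subsection{Energy inequalities}
For $m\ge2$ put
\begin{gather*}
P_m=\int|F|^m,\qquad D_m=\int|F|^{m-2}\cH^2,\\
R_m=\int(1+J)|F|^m+\oint\mu J(1+\lambda_\parallel).
\end{gather*}

\begin{lemma}\label{lem:energy}
Along a solution,
\begin{equation}\label{en1}
\frac1m\frac{\dtext P_m}{\dtext t}+\frac14D_m\le Cm^2\int(1+J)|F|^m+C\oint\mu J(1+\lambda_\parallel).
\end{equation}
If $H\in\CC^2(0,\infty)$ is convex and $\Pi(J)=H(J)-JH'(J)$, then
\begin{equation}\label{en2}
\frac{\dtext}{\dtext t}\int H(J)+\frac12\int H''|\nabla J|_\ba^2\le C\int(1+J)\big(|\Pi|+J^2H''\big).
\end{equation}
The constant $C$ depends only on $\X$ and $\Y$.
\end{lemma}

\begin{proof}
Let a dot denote the arclength derivative on $\partial\X$. There we have $2\langle U,n\rangle=\langle Fn,\dot F(in)\rangle-\langle F(in),\dot Fn\rangle$ and $\langle V,n\rangle=\dot\vartheta$. By~\eqref{bc}, $\vartheta=\arg\nu(h)-\arg n$. Differentiating~\eqref{bc} gives
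\begin{equation}\label{bdry}
\begin{gathered}
\langle U,n\rangle=s\kappa_\X-J\lambda_\parallel\kappa_\Y,\qquad\langle V,n\rangle=\lambda_\parallel\kappa_\Y-\kappa_\X,\\
\langle T,n\rangle=(s-J)\kappa_\X .
\end{gathered}
\end{equation}
Both $Fn$ and $(\cof F)n=\lambda_\parallel\nu$ are orthogonal to $\partial_th$. Integrating the difference quotients in $t$ by parts, we therefore find
\[
\frac1m\frac{\dtext P_m}{\dtext t}=-\int\langle\partial_th,\Delta_mh\rangle,\qquad
\frac{\dtext}{\dtext t}\int H=-\int H''\langle\nabla J,(\cof F)^T\partial_th\rangle .
\]

Lemma~\ref{lem:diss} and~\eqref{bdry} give
\[
-\int\langle\cL h,\Delta_mh\rangle\le-\frac12D_m-\frac{m-1}m\oint\kappa_\X|F|^m+\oint\mu J(\epsilon\kappa_\X+\lambda_\parallel\kappa_\Y).
\]
By~\eqref{noether} and~\eqref{phi},
\[
-\int\langle F\nabla\phi,\Delta_mh\rangle=\frac{m-1}m\Big(\oint\kappa_\X|F|^m+\int|F|^m\Delta\phi\Big)+\int\langle\nabla\phi,\Div A_m\rangle .
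\]
The two integrals of $\kappa_\X|F|^m$ cancel. By~\eqref{aprop}, the last two terms in~\eqref{flow} are bounded by $C\sqrt{J(1+J)}$. By~\eqref{pt3}, their contribution and that of $\Div A_m$ are together at most
\[
Cm\int\sqrt{1+J}\,|F|^{m-1}\cH\le\frac14D_m+Cm^2\int(1+J)|F|^m .
\]
This proves~\eqref{en1}.

By~\eqref{id1}, $(\cof F)^T\partial_th=\ba\nabla J+J\xi+2J\ba\nabla(\psi\circ h-\phi)$, where
\[
\xi=-V+\nabla\phi-(\cof F)^T\nabla\psi(h).
\]
Here $\langle\xi,n\rangle=0$ by~\eqref{phi} and~\eqref{bdry}, and $\Div\xi=\Delta\phi-J\Delta\psi(h)$. Since $\Pi'=-JH''$, the field $\xi$ contributes
\[
\int\langle\nabla\Pi,\xi\rangle=-\int\Pi\Div\xi\le C\int(1+J)|\Pi| .
\]
Finally $|\nabla(\psi\circ h-\phi)|_\ba^2\le C(1+J)$ by~\eqref{aprop}, and~\eqref{en2} follows from Young's inequality.
\end{proof}

\subsection{Absorbing the curvature terms}
The right side of~\eqref{en1} has higher order in $F$ than $P_m$. To absorb it, we show that $|F|^m$ is a weight of linear growth. The argument is the one behind the monotonicity formula for varifolds~\cite{All}.

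Fix $\rho_0\le1$ smaller than the width of a tubular neighborhood of $\partial\X$. For $0<\rho\le\rho_0$, let $e_m(\rho)$ be the supremum of the integrals of $|F|^m$ over the $\rho$-neighborhood of $\partial\X$ and over disks of radius $\rho$, all intersected with $\X$.

\begin{lemma}\label{lem:interp}
Let $h$ be a reflectable diffeomorphism with $P_p\le M$. For $m\ge2$ and $0<\rho\le\rho_0$ put
\[
N=\sqrt{1+D_p},\qquad K=\sqrt{e_m(\rho)D_m}+P_m/\rho .
\]
Then $R_m\le C\big(NK+\sqrt{NKD_m}\big)$, where $C=C(\X,\Y,p,m,M)$.
\end{lemma}

\begin{proof}
{\bf Step 1. (Linear growth.)} Extend $n$ to a bounded field $\zeta$ supported in the $\rho$-neighborhood of $\partial\X$, with $|D\zeta|\le C/\rho$. On the boundary $A_mn=\mu\lambda_\parallel^2n$. The divergence theorem for $A_m\zeta$ and $\mu J\zeta$, together with~\eqref{pt3}, gives
\begin{equation}\label{b1}
\oint\mu\lambda_\parallel^2+\oint\mu J\le CK .
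\end{equation}
Next let $x_0\in\R^2$ and $r<\rho/2$. Take
\[
\zeta=\eta(x)\,\frac{x-x_0}{\max\{|x-x_0|,r\}},
\]
where $\eta$ is a standard cutoff between $B(x_0,\rho/2)$ and $B(x_0,\rho)$. Since $A_m$ is positive definite with trace $|F|^m$, we have $\langle A_m,D\zeta\rangle=|F|^m/r$ in $B(x_0,r)$ and $\langle A_m,D\zeta\rangle\ge-C|F|^m/\rho$ elsewhere. Integration by parts, \eqref{pt3} and~\eqref{b1} yield
\[
\int_{B(x_0,r)\cap\X}|F|^m\le CKr .
\]
This is trivially true for $r\ge\rho/2$ as well. By~\eqref{MZ},
\begin{equation}\label{b2}
\int|b|\,|F|^m\le CK\,\|b\|_{\W^{1,1}} .
\end{equation}

{\bf Step 2. (The interior term.)} Where $J>1$ we have $|F|>1$, and so $|\nabla J|\le C|F|^{p-1}\cH$. Hence $\|(J-1)_+\|_{\W^{1,1}}\le CN$, and~\eqref{b2} gives $\int(1+J)|F|^m\le CNK$.

{\bf Step 3. (The boundary term.)} The function $\ell=J/|F|$ satisfies $\ell\le\min\{\lambda_1,\lambda_2\}\le\sqrt2\,\ell$. Put
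\[
\chi=(1-N/\ell)_+,\qquad b=\chi^2|F|^2 .
\]
Where $\chi>0$ we have $|F|\ge\sqrt J\ge\ell\ge N\ge1$, and $|\nabla\chi|\le C\cH/\ell$ by~\eqref{pt2}. With~\eqref{pt1} this gives $|\nabla b|\le C\chi|F|^2\cH/N$. Therefore
\[
\int|\nabla b|\le\frac{C\sqrt{D_p}}N\Big(\int b\,|F|^p\Big)^{1/2}\le C\sqrt{N\|b\|_{\W^{1,1}}} .
\]
In the last step we used~\eqref{b2} with $m=p$ and $\rho=\rho_0$, for which $K\le CN$. As $\int b\le C$, we conclude that $\|b\|_{\W^{1,1}}\le CN$. Now~\eqref{b2} gives $\int b\,|F|^m\le CNK$.

The function $g=\chi^2\mu J$ satisfies $|\nabla g|\le C\chi|F|^{m-1}\cH$. By~\eqref{trace} and Step~2,
\[
\oint g\lambda_\parallel\le C\Big(D_m\int b\,|F|^m\Big)^{1/2}+C\int J|F|^m\le C\big(\sqrt{NKD_m}+NK\big).
\]
At each boundary point either $\chi\ge\frac12$ or $\min\{\lambda_\perp,\lambda_\parallel\}\le3N$. Since $J=\lambda_\perp\lambda_\parallel$, in both cases
\[
\mu J\lambda_\parallel\le4g\lambda_\parallel+3N(\mu\lambda_\parallel^2+\mu J).
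\]
An application of~\eqref{b1} completes the proof.
\end{proof}

\begin{proposition}\label{prop:rate}
Given $M$, there is $\varepsilon_0>0$ such that the following holds along a solution at all times when $P_p\le M$.
\begin{enumerate}[\upshape(a)]
\item If $e_p(\rho)\le\varepsilon_0$, then $\frac{\dtext}{\dtext t}P_p+\frac18D_p\le C\rho^{-2}$.
\item For every $m\ge2$, $\frac{\dtext}{\dtext t}P_m+\frac18D_m\le C_m(1+D_p)P_m$.
\end{enumerate}
The constants depend only on $\X,\Y,p,M$, and in \textup{(b)} also on $m$.
\end{proposition}

\begin{proof}
By~\eqref{en1}, Lemma~\ref{lem:interp} and Young's inequality,
\[
\frac1m\frac{\dtext P_m}{\dtext t}+\frac18D_m\le C\sqrt{1+D_p}\,\Big(\sqrt{e_m(\rho)D_m}+P_m/\rho\Big).
\]
For (a) take $m=p$ and $C\sqrt{\varepsilon_0}\le\frac1{32}$. For (b) take $\rho=\rho_0$ and use $e_m\le P_m$. In both cases apply Young's inequality once more.
\end{proof}

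\section{Continuation of the flow}

We begin with a Liouville theorem. The use of bounded subsolutions and the weak Harnack inequality follows a scheme familiar from harmonic maps, compare~\cite{Ca}.

\begin{lemma}\label{lem:liouville}
Let $h$ be a smooth solution of $\partial_th=\cL h$ in $\R^2\times(-\infty,0]$ whose gradient stays in a compact subset of $GL^+$. Then $Dh$ is constant.
\end{lemma}

\begin{proof}
The scalar operator $L=\partial_t-\sum\ba^{ij}\partial_i\partial_j$ is uniformly parabolic, and $|LF|\le C|DF|^2$. By Lemma~\ref{lem:id},
\[
\partial_ts=\Div(F^T\cL h)-\langle\cL h,\Delta h\rangle\le\Div(\ba\nabla s)+\langle T,\nabla\log s\rangle-\tfrac12\cH^2 .
\]
Hence $Ls\le-c|DF|^2+C|\nabla s|^2$. For large $\Lambda$, the functions $e^{\Lambda s}$ and $e^{\Lambda s}+F_{kl}$ are thus bounded subsolutions of $L$.

Let $u$ be one of them, let $w=\sup u-u$ and fix $0<\delta<\frac12$. The weak Harnack inequality of Krylov and Safonov~\cite[Chapter VII]{Li} gives $\beta>0$ and $C$, independent of $R$, such that
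\[
\Big(R^{-4}\iint_{B_R\times(-R^2,-2\delta R^2)}w^\beta\Big)^{1/\beta}\le C\inf_{B_R\times(-\delta R^2,0]}w .
\]
The right side tends to zero as $R\to\infty$. Since $w$ is bounded and $\delta$ is arbitrary, the mean of $w^2$ over $B_R\times(-R^2,0)$ tends to zero. Consequently, so does the mean square oscillation $\omega(R)$ of $F$ over this cylinder.

Each row $v=\nabla h^k$ of $F$ solves the system $\partial_tv=\Div(\mathcal A(F)Dv)$, where
\[
\mathcal A(F)Z=\langle\ba,Z\rangle I-\tfrac12\cof Z+Z-Z^T .
\]
Indeed, $\cof Dv$ is divergence free and $Dv$ is symmetric. Let $Z_s$ and $Z_a$ be the symmetric and skew parts of $Z$. Because $\tr\ba=1$,
\[
\langle\mathcal A(F)Z,Z\rangle=\tr(\ba Z_s^2)+\tfrac32|Z_a|^2\ge c|Z|^2 .
\]
So $F$ solves a strongly parabolic system in divergence form, whose coefficients are bounded and uniformly continuous functions of $F$. For such systems the decay lemma of Giaquinta and Giusti~\cite{GG} provides $\varepsilon,\theta\in(0,1)$ such that $\omega(R)\le\varepsilon$ implies $\omega(\theta R)\le\frac12\omega(R)$. By scale invariance this holds for all $R$. Iterating from $R=\theta^{-j}r$ and letting $j\to\infty$, we get $\omega(r)=0$ for every $r$.
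\end{proof}

\begin{proposition}\label{prop:cont}
Let $h$ be a solution of~\eqref{flow} on $[0,t_*)$, $t_*<\infty$. If $P_p$ is bounded and $\int_0^{t_*}D_p\,\dtext t<\infty$, then $h$ extends beyond $t_*$.
\end{proposition}

\begin{proof}
The constants in this proof may depend on the solution.

{\bf Step 1. ($|F|$ and $1/J$ are bounded.)} Apply Gronwall's lemma to Proposition~\ref{prop:rate}(b) and to~\eqref{en2} with $H=J^{-m}$. It shows that $|F|$ and $1/J$ are bounded in every $\LL^m(\X)$, uniformly for $t<t_*$. We pass to $m=\infty$ by the Moser--Alikakos iteration~\cite{Al}.

Let $g=|F|$ or $g=1/J$, and put $u=g^{m/2}$, $m\ge2$. Estimate the boundary term in~\eqref{en1} by~\eqref{trace} and~\eqref{pt3}. Then~\eqref{en1} and~\eqref{en2} both give
\[
\frac{\dtext}{\dtext t}\int u^2+\frac cm\int|\nabla u|_\ba^2\le Cm^3\int(1+|F|^2)u^2,
\]
with constants independent of $m$. Since $|F|^2$ is bounded in $\LL^3$, the right side is at most
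\[
Cm^3\|u\|_3^2\le Cm^3\|u\|_6^{8/5}\|u\|_1^{2/5}.
\]
Moreover $|\nabla u|^2\le C|F|^2J^{-1}|\nabla u|_\ba^2$, and $|F|^2/J$ is bounded in $\LL^3$. Hence
\[
\|u\|_6^2\le C\|\nabla u\|_{3/2}^2+C\|u\|_1^2\le C\int|\nabla u|_\ba^2+C\|u\|_1^2 .
\]
Young's inequality now yields $\frac{\dtext}{\dtext t}\int g^m\le Cm^{19}(\int g^{m/2})^2$. Thus the numbers $G_m=\sup_t\|g\|_m$ satisfy
\[
G_m\le(Cm^{19})^{1/m}\max\big\{\|g(0)\|_\infty,\,G_{m/2}\big\}.
\]
Iterating over $m=2^j$ shows that $g$ is bounded.

{\bf Step 2. (The second derivatives are bounded.)} We work on the doubles. Suppose that there are points $(x_j,t_j)$ with $t_j\to t_*$ and
\[
\Lambda_j=|\nabla\dtext h|(x_j,t_j)=\max_{t\le t_j}|\nabla\dtext h|\to\infty .
\]
Passing to a subsequence, choose conformal charts around the limits of $x_j$ and $h(x_j,t_j)$, and put
\[
h_j(x,t)=\Lambda_j\big[h(x_j+x/\Lambda_j,\,t_j+t/\Lambda_j^2)-h(x_j,t_j)\big].
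\]
By Step~1 the gradients $Dh_j$ lie in a fixed compact subset of $GL^+$. By~\eqref{chart}, $D^2h_j$ and $\partial_th_j$ are bounded. So $Dh_j$ is uniformly H\"older continuous in space and time, and Schauder estimates give local bounds in $\CC^{2+\alpha,1+\alpha/2}$. After a linear change of time, a subsequence converges to a solution as in Lemma~\ref{lem:liouville} whose second derivatives do not all vanish at the origin. This is a contradiction.

Thus the second derivatives are bounded. The same Schauder estimates bound $h(t)$ in $\CC^{2,\alpha}$ as $t\to t_*$, and local existence extends the solution.
\end{proof}

\section{Proof of Theorem~\ref{thm:reg}}

\subsection{Minimality bounds the dissipation}
For $0<\delta\le1$ put
\[
\mathsf E_\delta[h]=\int|F|^p+(J+\delta)^{-q},\qquad \mathsf D_\delta[h]=D_p+\int(J+\delta)^{-q-2}|\nabla J|_\ba^2 .
\]
The parameter $\delta$ spares us from approximating $h_\circ$ in the singular energy itself.

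\begin{lemma}\label{lem:good}
There are reflectable diffeomorphisms $h_j$ and numbers $\delta_j\in(0,1]$ such that $h_j\to h_\circ$ uniformly and in $\W^{1,p}$, and $\sup_j\mathsf D_{\delta_j}[h_j]<\infty$.
\end{lemma}

\begin{proof}
Let $M=\En[h_\circ]+1$ and take $\varepsilon_0$ from Proposition~\ref{prop:rate}. Let $\mathcal B$ be the closed ball of radius $\eta$ about $h_\circ$ in $\W^{1,p}$. Choose first $\rho$ and then $\eta$ so small that $P_p\le M$ and $e_p(\rho)\le\varepsilon_0$ on $\mathcal B$, and that $h_\circ$ minimizes $\En$ in $\mathcal B\cap\Mp$.

After decreasing $\varepsilon_0$ we may assume that the reflectable diffeomorphisms in $\mathcal B$ are equicontinuous. This is clear for $p>2$. For $p=2$, the Courant--Lebesgue lemma surrounds each point of $\widehat\X$ by a small circle whose image is short. The image of the enclosed disk has area at most $C\varepsilon_0$, so it is the small one of the two domains bounded by this curve.

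The functional $\mathsf E_\delta$ is continuous on $\Mp$ in the norm topology, and $\mathsf E_\delta\le\En$. By Lemma~\ref{lem:approx} there are reflectable diffeomorphisms $g_j\to h_\circ$ in the interior of $\mathcal B$ with $\mathsf E_{1/j}[g_j]\le\En[h_\circ]+1/j$. Let $g_j(t)$ be the solution of~\eqref{flow} starting from $g_j$. Let $\tau_j$ be the supremum of those $\tau\le1$ for which this solution exists and stays in $\mathcal B$ on $[0,\tau]$.

We use Proposition~\ref{prop:rate}(a), and~\eqref{en2} with $H=(J+1/j)^{-q}$. For this $H$ we have $|\Pi|+J^2H''\le(1+q)^2H$ and $(1+J)H\le2H+J$. Since $\int J=|\Y|$, Gronwall's lemma gives
\begin{equation}\label{main}
\mathsf E_{1/j}[g_j(t)]+c\int_0^t\mathsf D_{1/j}[g_j(t')]\,\dtext t'\le\En[h_\circ]+\frac1j+Ct
\end{equation}
for $t<\tau_j$, with constants independent of $j$. By Proposition~\ref{prop:cont} the solution exists beyond $\tau_j$. Hence~\eqref{main} holds for $t=\tau_j$ too, and $g_j(\tau_j)\in\partial\mathcal B$ if $\tau_j<1$.

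We claim that
\begin{equation}\label{strong}
g_j(t_j)\to h_\circ\ \text{ in }\W^{1,p}\qquad\text{whenever }t_j\le\tau_j\text{ and }t_j\to0 .
\end{equation}
By~\eqref{main} and Proposition~\ref{prop:rate}(b), $\int_0^{\tau_j}D_2\,\dtext t\le C$. The right side of~\eqref{flow} is bounded by $C(\cH+|F|+J)$, so $\|g_j(t)-g_j\|_1\le C\sqrt t$. Thus $g_j(t_j)\rightharpoonup h_\circ$. By~\eqref{main} and~\eqref{lsc}, $\limsup\|Dg_j(t_j)\|_p\le\|Dh_\circ\|_p$. Uniform convexity gives~\eqref{strong}. The claim holds along subsequences as well, so $\tau_*=\liminf\tau_j>0$.

Fix $0<t<\tau_*$. Every subsequence of $g_j(t)$ has a further subsequence which converges weakly and uniformly. The limit lies in $\mathcal B$, and it is monotone as a uniform limit of homeomorphisms. By~\eqref{lsc} and the minimality of $h_\circ$,
\[
\liminf_{j\to\infty}\mathsf E_{1/j}[g_j(t)]\ge\En[h_\circ].
\]
Now~\eqref{main} gives $\limsup_j\int_0^t\mathsf D_{1/j}\,\dtext t'\le Ct$. Letting $t\to0$, we find a subsequence and times $t_j\to0$ at which $\mathsf D_{1/j}[g_j(t_j)]$ is bounded. By~\eqref{strong} and equicontinuity, the maps $h_j=g_j(t_j)$ have the required properties.
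\end{proof}

\subsection{The equation holds almost everywhere}
From now on $h=h_\circ$, and $F_j=Dh_j$, $J_j=\det F_j$ refer to the maps of Lemma~\ref{lem:good}. We may assume that $F_j\to F$ almost everywhere. By Egorov's theorem, almost all of $\X$ is exhausted by an increasing sequence of sets $\X_k$ on which $F_j\to F$ uniformly and $F$ stays in a compact subset of $GL^+$. On each $\X_k$ the sequence $DF_j$ is bounded in $\LL^2$. After passing to a diagonal subsequence, $DF_j\rightharpoonup\mathbf D$ in every $\LL^2(\X_k)$. The measurable tensor $\mathbf D$ has the symmetry of a second derivative.

For an expression in $F$ and $DF$, let square brackets indicate that $DF$ is replaced by $\mathbf D$. Lemma~\ref{lem:point} is purely algebraic, so it applies to the bracketed expressions. By lower semicontinuity on each $\X_k$,
\[
G=|F|^{p/2-1}[\cH]\in\LL^2(\X).
\]
We shall repeatedly use the following consequence of the construction.
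\begin{itemize}
\item[($*$)] Consider an expression linear in $DF$, whose coefficients are continuous functions of $F\in GL^+$. If it is equiintegrable along $h_j$, then it converges weakly in $\LL^1(\X)$ to its bracketed version.
\end{itemize}
In particular, for $\Gamma\in\CC^1(GL^+)$ with compact support,
\begin{equation}\label{chain}
\Gamma(F)\in\W^{1,2}(\X)\qquad\text{and}\qquad\nabla\Gamma(F)=[\nabla\Gamma(F)].
\end{equation}

Inner variations are admissible for $h$. They give
\begin{equation}\label{inner}
\int\langle\Sigma,D\xi\rangle=0\quad\text{for all }\xi\in\CC^1(\overline\X,\R^2)\text{ tangent to }\partial\X,
\end{equation}
where $\Sigma=(|F|^p+J^{-q})I-F^TS$ is the energy-momentum tensor. By~\eqref{stress},
\[
\Sigma=QI+pA_p,\qquad Q=(1+q)J^{-q}-(p-1)|F|^p .
\]
By~\eqref{pt3}, along $h_j$ the field $\Div A_p$ is bounded by $|F_j|^{p/2}$ times a bounded sequence in $\LL^2$. It is equiintegrable, because $F_j$ converges in $\LL^p$. By ($*$), the distributional divergence of $A_p(F)$ is $[\Div A_p]$. Hence~\eqref{inner} shows that $Q\in\W^{1,1}(\X)$ and $\nabla Q=-p[\Div A_p]$. Therefore
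\begin{equation}\label{gradQ}
|\nabla Q|\le C\,|F|^{p/2}G .
\end{equation}

Two Sobolev functions have equal gradients almost everywhere on the set where they coincide. Comparing $Q$ with the functions in~\eqref{chain}, we see that $\nabla Q=[\nabla Q]$. Thus $[\Div\Sigma]=0$. The identity $\Div\Sigma=-F^T\Div S$ uses only the symmetry of second derivatives, so
\begin{equation}\label{EL}
[\Div S]=p\,[\Delta_ph]+q(q+1)J^{-q-2}(\cof F)[\nabla J]=0\quad\text{a.e.}
\end{equation}
With~\eqref{pt3} this gives
\begin{equation}\label{gradJ}
\big|(\cof F)[\nabla J]\big|\le C\,J^{q+3/2}\,|F|^{p/2}G .
\end{equation}

\subsection{Two Sobolev inequalities}
Estimate~\eqref{gradQ} concerns a gradient in $\X$, whereas~\eqref{gradJ} concerns a gradient in $\Y$. To make this precise, let $\gamma\in\CC^1(0,\infty)$ be nonnegative, with $\gamma'$ of compact support, and let $\zeta\in\CC^1_0(\Y,\R^2)$. Then
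\[
\int\gamma(J_j)\,J_j\,(\Div\zeta)(h_j)=-\int\gamma'(J_j)\big\langle(\cof F_j)\nabla J_j,\zeta(h_j)\big\rangle .
\]
By~\eqref{pt1} and the bound on $\mathsf D_{\delta_j}[h_j]$, the fields $\gamma'(J_j)(\cof F_j)\nabla J_j$ are equiintegrable. So we may pass to the limit by ($*$). Let $f$ be the measurable inverse from Section~\ref{sec:jac}. The limit identity says that $\gamma(J)\circ f$ has bounded variation in $\Y$, with total variation at most $\int|\gamma'(J)|\,|(\cof F)[\nabla J]|$. The Sobolev inequality in $\Y$ and~\eqref{gradJ} yield
\begin{equation}\label{sobY}
\Big(\int\gamma(J)^2J\Big)^{1/2}\le C\int|\gamma'(J)|\,J^{q+3/2}\,|F|^{p/2}G+C\int\gamma(J)\,J .
\end{equation}

Put
\[
\Theta=\max\{1,|Q|,J^{-q}\},\qquad I_k=\int\Theta^k .
\]
Then $I_1<\infty$, and the definition of $Q$ shows that $|F|^p\le C\Theta$. Suppose that $I_k<\infty$ for some integer $k\ge1$, and let $l=\frac{k+1}2$. By the Cauchy--Schwarz inequality,
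\begin{equation}\label{CS}
\int\Theta^{l-1}|F|^{p/2}G+\int\Theta^l\le C\sqrt{I_k} .
\end{equation}
By~\eqref{gradQ} and~\eqref{CS}, $|Q|^l\in\W^{1,1}(\X)$, and the Sobolev inequality in $\X$ gives
\[
\int|Q|^{k+1}\le Ck^2I_k .
\]
In~\eqref{sobY} let $\gamma(J)$ increase to $J^{-lq-1/2}$, with $|\gamma'(J)|\le(lq+\frac12)J^{-lq-3/2}$. Since $\gamma(J)J\le\Theta^l+J$, it follows from~\eqref{CS} that
\[
\int J^{-q(k+1)}\le Ck^2I_k .
\]
Consequently $I_{k+1}\le Ck^2I_k$, with $C$ independent of $k$. By induction, $I_k\le C^k(k!)^2\le C^k(2k)!$ for all $k$. Summing the series of $\cosh(c\sqrt\Theta)$ for small $c$ proves~\eqref{exp}.

\subsection{The Euler--Lagrange system}
We now know that $|F|$ and $1/J$ are integrable to every power. By~\eqref{pt1}, $\mathbf D\in\LL^r(\X)$ for all $r<2$. Let $\Gamma\in\CC^1(GL^+)$, and suppose that $\Gamma$ and its derivative are bounded by a power of $|F|+1/J$. Multiply $\Gamma$ by a cutoff function of $(|F|+1/J)/k$, apply~\eqref{chain}, and let $k\to\infty$. By dominated convergence, $\Gamma(F)\in\W^{1,r}(\X)$ and $\nabla\Gamma(F)=[\nabla\Gamma(F)]$.

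Thus $F$, $F^{-1}$, $S$ and $\Sigma$ belong to $\W^{1,r}(\X)$, and~\eqref{EL} becomes $\Div S=0$. Integrating~\eqref{inner} by parts, we find that
\[
\langle Sn,F(in)\rangle=-\langle\Sigma n,in\rangle=0\quad\text{a.e. on }\partial\X .
\]
The vector $F(in)$ is the derivative of $h$ along $\partial\X$, so it is tangent to $\partial\Y$. It does not vanish, because the trace of $F$ is invertible. Hence $Sn$ is normal to $\partial\Y$. The proof of Theorem~\ref{thm:reg} is complete. \qed

\section{Proof of Theorem~\ref{thm:homeo}}

We keep the notation of the previous section. By~\eqref{exp}, $h\in\W^{1,m}(\X)$ for all $m<\infty$. For $\zeta\in\CC_0^1(\Y,\R^2)$ the identity
\[
\int x\,J\,(\Div\zeta)(h)=-\int(\cof F)^T\zeta(h)
\]
holds for each $h_j$, and therefore for $h$. After a change of variables it says that the measurable inverse $f$ has the weak derivative $Df=F^{-1}\circ f$. By~\eqref{exp},
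\[
\int_\Y|Df|^m=\int_\X|F|^mJ^{1-m}<\infty\qquad\text{for all }m<\infty .
\]
So $f$ agrees almost everywhere with a continuous map $\tilde f$ on $\overline\Y$. Since $J>0$ almost everywhere, the preimage under $h$ of a null set is a null set. Hence $\tilde f(h(x))=x$ for almost every $x\in\X$ and, by continuity, for every $x\in\overline\X$. Thus $h$ is injective on $\overline\X$. It is a continuous surjection of compact sets, so it is a homeomorphism of $\overline\X$ onto $\overline\Y$, with inverse $\tilde f\in\W^{1,m}(\Y)$. \qed

\end{document}
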